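\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ric}{\mathrm{Ricci}}
\newcommand{\bRic}{\mathbf{Ricci}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\lip}{\operatorname{lip}}
\renewcommand{\H}{{\mathrm H}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\D}{{\mathrm D}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dm}{\,\d\mm}
\newcommand{\rcdkn}{\mathrm{RCD}^*(K,N)}
\newcommand{\rcd}{\mathrm{RCD}(K,\infty)}
\newcommand{\rcdp}{\mathrm{RCD}(K',\infty)}
\newcommand{\Test}{\mathrm{TestF}}
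\newcommand{\Testb}{\mathrm{TestF}^\infty}
\newcommand{\dloc}{\dim_{\rm loc}}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Le}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Id}{{\rm Id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title{\bf Dimension, density and Ricci tensor\\ on $\rcd$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $\rcd$ space has a constant dimension $n\le\infty$. If $n$ is finite, then the space is $n$-rectifiable, its measure has a density $\theta$ with respect to $\Ha^n$, and $\Delta f=\tr\H_f+\la\nabla\log\theta,\nabla f\ra$. This identifies Han's $N$-Ricci tensor and strengthens his characterization of $\rcdkn$ spaces. It also shows that an $\rcd$ space whose reference measure is a Hausdorff measure is non-collapsed, which removes the rectifiability assumption from a theorem of Brena and Gennaioli.
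\end{abstract}

\textbf{Keywords}: curvature-dimension condition, Ricci tensor, Fisher information, constancy of dimension, rectifiability.

\tableofcontents

\section{Introduction}

Consider a complete connected $n$-dimensional Riemannian manifold carrying the measure $\mm=\theta\Ha^n$, with $\theta$ smooth and positive. Its Laplacian is
\begin{equation}\label{drift}
\Delta f=\tr\H_f+\la\nabla\log\theta,\nabla f\ra,
\end{equation}
where $\H_f$ is the Hessian of $f$, and its weighted Ricci tensor is given by $\Ric(\nabla f,\nabla f)=\Gamma_2(f)-|\H_f|^2$. According to Bakry-\'Emery theory (see \cite{BGL}), the condition ${\rm CD}(K,N)$ with $N>n$ amounts to
\begin{equation}\label{be}
\Ric-\frac{\d\log\theta\otimes\d\log\theta}{N-n}\ge K .
\end{equation}
For $N=n$ it says that $\theta$ is constant and $\Ric\ge K$, and for $N<n$ it fails. Thus the passage from ${\rm CD}(K,\infty)$ to ${\rm CD}(K,N)$ is governed by two geometric data, the integer $n$ and the density $\theta$.

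\bigskip

On the $\rcdp$ spaces of Ambrosio-Gigli-Savar\'e \cite{AGS-M}, a tangent module, a Hessian and a measure-valued tensor $\bRic$ were constructed by Gigli \cite{G-N}. Han \cite{Han} then defined a tensor $\bRic_N$, in which $n$ is replaced by the local dimension $\dloc$ of the tangent module and $\d\log\theta$ by the defect $V\mapsto\dv V-\tr\nabla V$. He proved that an $\rcdp$ space is $\rcdkn$ exactly when $\dloc\le N$ almost everywhere, the defect vanishes on $\{\dloc=N\}$, and $\bRic_N\ge K$. Comparing this with the smooth statement leads to three questions about an arbitrary $\rcdp$ space.
\begin{itemize}
\item[1)] Is $\dloc$ constant, so that it suffices to bound it on one set of positive measure?
\item[2)] If $\dloc=n<\infty$, is the space $n$-rectifiable, with a density $\theta$ with respect to $\Ha^n$?
\item[3)] Is $\theta$ differentiable in some sense, and does \eqref{drift} hold?
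\end{itemize}

Much is known if the space is already assumed to be $\rcdkn$ for some finite $N$. Rectifiability is then due to Mondino-Naber \cite{MN}, the absolute continuity of the measure was proved in \cite{DMR,GP,KM}, and the constancy of the dimension is the theorem of Bru\`e-Semola \cite{BS}, which extends the one of Colding-Naber \cite{CN} for Ricci limits. When $n=N$ the density is constant, by Honda \cite{Ho1} and Brena-Gigli-Honda-Zhu \cite{BGHZ}. Honda conjectured that $\theta$ is always differentiable almost everywhere and satisfies \eqref{drift}, see \cite[Conjecture 5.1]{Ho2}. Recently Ren \cite[Theorem 1.2]{Ren} proved that $\log\theta\in L^2_{\rm loc}$ and that \eqref{drift} holds in a distributional sense. These works depend on consequences of $N<\infty$ such as doubling, compactness of blow-ups and Gaussian bounds. They are therefore of no help when, as in Han's criterion, the existence of a finite $N$ is the thing to be proved. Nor does finiteness of $\dloc$ provide such an $N$: the interval $[0,1]$ with the measure $e^{-1/x}\d x$ is ${\rm RCD}(0,\infty)$ but not locally doubling.

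For $N=\infty$, the closest result we know is due to Brena-Gennaioli \cite[Theorem 1.1]{BG}. They show that an $\rcd$ space with $\mm=\Ha^n$ is ${\rm RCD}(K,n)$ \emph{provided that it is $n$-rectifiable}, and they leave open whether this proviso is needed. They point out in \cite[Remark 1.5]{BG} that for $\mm=\Ha^n$ rectifiability is equivalent to $\dloc=n$ a.e., so that the difficulty is to exclude sets on which $\dloc<n$.

\bigskip

In this paper we answer the three questions affirmatively on every $\rcdp$ space, with no assumption of doubling, local compactness or finite mass (Theorems \ref{th-const} and \ref{th-density}). Honda's conjecture, in its original pointwise form, is the special case of $\rcdkn$ spaces.

The outcome is our main result, Theorem \ref{th-main}: an $\rcdp$ space is $\rcdkn$ if and only if \emph{some} set of positive measure is $\Ha^{\lfloor N\rfloor+1}$-negligible and the Bakry-\'Emery condition \eqref{be} holds, with the same convention as above for $N=n$. The existence of $n$, $\theta$ and $\d\log\theta$ is part of the conclusion. In Corollary \ref{cor} we deduce that if $(X,\d,\Ha^s)$ is $\rcd$ for a real number $s$, then $s$ is an integer and the space is ${\rm RCD}^*(K,s)$. This settles the question of Brena-Gennaioli.

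The proofs use the heat kernel in place of balls. In Section \ref{sec-fisher} we show that at almost every point of $\{\dloc=n\}$ the Fisher information of the heat kernel is at most $(n+o(1))/2t$, whatever the dimension is elsewhere. On manifolds with non-negative Ricci curvature the bound $n/2t$ is classical, see \cite{Ni}. The dissipation inequality and the integration by parts behind our estimate also appear, for $N<\infty$, in \cite[Section 2]{Ren}. What is added here is the use of the logarithmic Sobolev inequality to discard the region where the dimension is unknown. In Section \ref{sec-const} we compare different regions by means of flows, as in \cite{CN,BS}. Since no Lipschitz-type estimate for the flows is at hand, we transport oscillating functions and use only the commutator estimate of Ambrosio-Trevisan \cite{AT}. In Section \ref{sec-density} the sharp constant in the Fisher bound produces almost isometric charts, and \eqref{drift} follows from Malliavin's integration by parts \cite{Mal} in these charts.

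\section{Preliminaries}

Throughout, $M=(X,\d,\mm)$ is an $\rcdp$ space, where $(X,\d)$ is complete, separable and not a single point, and $\mm$ has full support and is finite on bounded sets. We put $\kappa:=\max\{-K',0\}$. Recall that $X$ is a length space, and that for each $x\in X$ we have $\int e^{-c\,\d^2(x,\cdot)}\dm<\infty$ if $c$ is large. Hausdorff measures are normalized so that $\Ha^n=\Le^n$ on $\R^n$. Matrices and tensors carry the Hilbert-Schmidt norm $|\cdot|$.

We use the calculus of \cite{Sav,G-N}. Let $\D(\Delta)$ be the domain of the Laplacian in $L^2$, with the graph norm, and let
\begin{align*}
\Test&:=\{f\in\D(\Delta)\cap L^\infty:\ |\nabla f|\in L^\infty,\ \Delta f\in W^{1,2}\},\\
\Testb&:=\{f\in\Test:\ \Delta f\in L^\infty\}.
\end{align*}
Test functions are identified with their Lipschitz representatives. Both classes are dense in $W^{1,2}$ and in $\D(\Delta)$. They are stable under composition with smooth functions of several variables vanishing at the origin, and the usual chain rules hold. For $f,f'\in\Test$ we have $\la\nabla f,\nabla f'\ra\in W^{1,2}$ and
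\begin{equation}\label{leib}
\d\la\nabla f,\nabla f'\ra=\H_f(\nabla f',\cdot)+\H_{f'}(\nabla f,\cdot).
\end{equation}
In particular $|\nabla f|\in W^{1,2}$ and $|\nabla|\nabla f||\le|\H_f|$. The measure ${\bf\Gamma}_2(f)=\frac12{\bf\Delta}|\nabla f|^2-\la\nabla f,\nabla\Delta f\ra\mm$ satisfies (see \cite[Theorem 3.3.8, Corollary 3.3.9]{G-N})
\begin{equation}\label{bochner}
{\bf\Gamma}_2(f)\ge\big(|\H_f|^2-\kappa|\nabla f|^2\big)\mm,\qquad
\int(\Delta f)^2\dm\ge\int|\H_f|^2-\kappa|\nabla f|^2\dm ,
\end{equation}
so the Hessian extends continuously to $\D(\Delta)$.

Let $\{E_n\}_{0\le n\le\infty}$ be the dimensional decomposition of the tangent module $L^2(TM)$, so that $\dloc=n$ on $E_n$. For $u=(u_1,\dots,u_k)\in\Test^k$ we denote by $g_u:=(\la\nabla u_i,\nabla u_j\ra)_{ij}$ the Gram matrix. Fix a countable $\Q$-linear space $\mathcal A\subset\Testb$ which is dense in $W^{1,2}$. The gradients of its elements generate $L^2(TM)$. Hence for finite $k$ the sets $\{\det g_u>0\}$, $u\in\mathcal A^k$, cover almost all of $\{\dloc\ge k\}$. Composing with rational matrices we see that, for every $\eps>0$,
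\begin{equation}\label{cover}
\{\dloc\ge k\}\subset\bigcup_{u\in\mathcal A^k}\{|g_u-\Id|^2<\eps\}\quad\text{up to a negligible set.}
\end{equation}

Finite sums of vector fields $f'\nabla f$ with $f,f'\in\Test$ are dense in the space $H^{1,2}_H(TM)$, and the maps $V\mapsto V,\nabla V,\dv V$ are continuous from this space to $L^2$. Gigli's tensor is defined on it and satisfies $\bRic(V,V)\ge K'|V|^2\mm$, see \cite[Theorem 3.6.7]{G-N}. The following is the result we are going to improve.

\begin{proposition}[{\cite[Propositions 3.2, 4.1 and Theorem 4.3]{Han}}]\label{han}
Let $K\in\R$ and $N\in[1,\infty)$. The space $M$ is $\rcdkn$ if and only if $\dloc\le N$ a.e. and every $V\in H^{1,2}_H(TM)$ satisfies $\tr\nabla V=\dv V$ a.e. on $\{\dloc=N\}$ and
\[
\bRic_N(V,V):=\bRic(V,V)-\chi_{\{\dloc<N\}}\frac{(\dv V-\tr\nabla V)^2}{N-\dloc}\,\mm\ \ge\ K|V|^2\mm .
\]
\end{proposition}

Next we collect the facts we need about the heat flow $P_t$. The gradient flow of the entropy starting at $\delta_x$ consists of probability measures $\nu_{x,t}=p_t(x,\cdot)\mm$, with $p_t$ jointly Borel and $p_{t+s}(x,\cdot)=P_s\,p_t(x,\cdot)$. We always use the pointwise version $P_tf(x)=\int f\,\d\nu_{x,t}$. For bounded $f$ it is Lipschitz in $x$ and continuous in $t>0$, and for $f\in L^2\cap L^\infty$ it belongs to $\Test$. The entropy and the Fisher information are
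\[
\Ent(\nu_{x,t}):=\int\log p_t(x,\cdot)\,\d\nu_{x,t},\qquad I_x(t):=4\int\big|\nabla\sqrt{p_t(x,\cdot)}\big|^2\dm .
\]

\begin{proposition}\label{heat}
The following hold, with $C=C(\kappa)$.
\begin{itemize}
\item[(a)] {\rm(\cite{AGS-M,AGMR})} The maps $t\mapsto\nu_{x,t}$, with values in the Wasserstein space $(\mathcal P_2(X),W_2)$, and $t\mapsto\Ent(\nu_{x,t})$ are locally absolutely continuous on $(0,\infty)$. For a.e. $t$ the first has speed $\sqrt{I_x(t)}$ and the second has derivative $-I_x(t)$. Moreover $W_2(\nu_{x,t},\delta_x)\to0$ as $t\to0$, and $\sup_{t\le1}t^2I_x(t)<\infty$ for every $x$.
\item[(b)] {\rm(\cite{AGS-B,Sav})} We have $|\nabla P_tf|\le e^{\kappa t}P_t|\nabla f|$ a.e. for $f\in W^{1,2}$, and $(\lip P_tf)^2\le e^{2\kappa t}P_t(|\nabla f|^2)$ everywhere for $f\in\Test$. For $f\in L^2\cap L^\infty$ and $t\le1$ we have $t|\nabla P_tf|^2\le CP_t(f^2)$ a.e.
\item[(c)] {\rm(Wang's Harnack inequality, \cite{Li})} For $f\in L^\infty$, $x,y\in X$ and $t\le1$,
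\[
(P_tf(y))^2\le e^{C\d^2(x,y)/t}P_t(f^2)(x).
\]
\item[(d)] {\rm(\cite[Chapter III]{Stein})} If $f\in L^2$, then $\sup_{t\in\Q,\,t>0}P_t|f|\in L^2$. If $f\in L^\infty$, then $P_tf\to f$ a.e. as $t\to0$.
\end{itemize}
\end{proposition}

The last bound in (a) is the regularization estimate for EVI gradient flows, combined with the fact that the entropy is bounded below on $W_2$-bounded sets. The convergence in (d) is usually stated in $L^2$. It extends to $L^\infty$ by applying it to $(\|f\|_\infty\pm f)\chi_B$ for large balls $B$ and using $P_t1=1$.

We note two consequences of (c). If $\nu_{x,t}(B)=0$, then $P_t\chi_B\equiv0$ and $\mm(B)=0$. Also, exchanging $x$ and $y$ and integrating over $y\in B_1(x)$ shows that $f\mapsto P_tf(x)$ is bounded on $L^2$. Together with the semigroup law this gives
\begin{equation}\label{kernel}
p_t(x,\cdot)>0\ \text{ a.e.},\qquad p_t(x,\cdot)\in\D(\Delta)\qquad\text{for all }x\in X,\ t>0.
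\end{equation}

The local logarithmic Sobolev inequality is well known (see \cite{BGL}, and \cite{Tam} for $\rcd$ spaces). We include the argument because we need it at every point and for functions that are not Lipschitz.

\begin{lemma}\label{lsi}
Let $x\in X$, $0<t\le1$, $\nu=\nu_{x,t}$ and $w\in W^{1,2}\cap L^\infty$. Then
\[
\int w^2\log\frac{w^2}{\int w^2\,\d\nu}\,\d\nu\le4e^{2\kappa}t\int|\nabla w|^2\,\d\nu .
\]
\end{lemma}
\begin{proof}
Assume first that $|\nabla w|$ is bounded, and let $f=w^2+c$ with $c>0$. For $0\le\psi\in L^1\cap L^\infty$, the derivative of $s\mapsto\int P_s\psi\,P_{t-s}f\log P_{t-s}f\dm$ is $\int P_s\psi\,|\nabla P_{t-s}f|^2/P_{t-s}f\dm$. By Proposition \ref{heat}(b) and the Cauchy-Schwarz inequality,
\[
|\nabla P_{t-s}f|^2/P_{t-s}f\le e^{2\kappa}P_{t-s}(|\nabla f|^2/f)\le4e^{2\kappa}P_{t-s}(|\nabla w|^2).
\]
Integrating in $s$ and letting $c\to0$ proves the inequality for a.e. $x$, and then for every $x$ because both sides are continuous. For general $w$, apply this to $P_\delta w$ at time $t-\delta$. We have $P_{t-\delta}(|\nabla P_\delta w|^2)\le e^{2\kappa\delta}P_t(|\nabla w|^2)$. As $\delta\to0$, $P_\delta w\to w$ boundedly in measure and $p_{t-\delta}(x,\cdot)\to p_t(x,\cdot)$ in $L^1$, which gives the claim.
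\end{proof}

We also need regular Lagrangian flows.

\begin{proposition}[{\cite{AT}; see \cite[Theorem 1.12]{ABS} for this formulation}]\label{flow}
Let $f\in\Testb$ and $L=\|\Delta f\|_\infty$. There is a Borel map $(t,x)\mapsto F_t(x)$ from $[0,\infty)\times X$ to $X$ such that $F_{t+s}=F_t\circ F_s$ a.e., $(F_t)_\#\mm=r_t\mm$ with $e^{-Lt}\le r_t\le e^{Lt}$, and
\begin{equation}\label{ode}
\psi\circ F_t-\psi=\int_0^t\la\nabla\psi,\nabla f\ra\circ F_s\,\d s\quad\text{a.e., for all }\psi\in W^{1,2},\ t\ge0.
\end{equation}
\end{proposition}

We close the section with the notion of differentiability used in \cite[Section 5]{Ho2}.

\begin{definition}[Differentiability almost everywhere]
A Borel function $\zeta$ is \emph{differentiable a.e.} on a Borel set $U$ if almost all of $U$ is covered by countably many Borel sets $A_j$, on each of which $\zeta$ agrees with a Lipschitz function $\zeta_j$ of bounded support. We then put $\nabla\zeta:=\nabla\zeta_j$ on $A_j$.
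\end{definition}

By locality of the gradient, $\nabla\zeta$ is a well defined measurable vector field on $U$. It obeys the Leibniz and chain rules, it agrees with the usual gradient if $\zeta\in W^{1,2}$, and it vanishes a.e. on the preimage under $\zeta$ of any $\Le^1$-negligible set.

\section{Fisher information of the heat kernel}\label{sec-fisher}

The aim of this section is to bound $I_x(t)$ in terms of the local dimension at $x$. Fix $x\in X$ and write $p_t,\nu_t,I$ for $p_t(x,\cdot),\nu_{x,t},I_x$. By \eqref{kernel} we can define the gradient and the Hessian of $\log p_t$ as
\[
Z_t:=\frac{\nabla p_t}{p_t},\qquad T_t:=\frac{\H_{p_t}}{p_t}-\frac{\d p_t\otimes\d p_t}{p_t^2}.
\]
Then $I(t)=\int|Z_t|^2\,\d\nu_t$, and we put $J(t):=\int|T_t|^2\,\d\nu_t\in[0,\infty]$. For $u\in(\Testb)^n$ let
\[
Y_u:=\sum_{i=1}^n\Big(\Delta u_i\nabla u_i+\frac12\nabla|\nabla u_i|^2\Big),\qquad h_u:=|Y_u|^2\in L^1 .
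\]

\begin{lemma}\label{three}
The following hold.
\begin{itemize}
\item[(i)] For $0<t_1<t_2\le1$,
\[
e^{-2\kappa t_2}I(t_2)+2\int_{t_1}^{t_2}e^{-2\kappa t}J(t)\,\d t\le e^{-2\kappa t_1}I(t_1).
\]
\item[(ii)] If $t\le1$, $\lambda>0$ and $\nu_t(B)\le e^{-\lambda}$, then
\[
\int_B|Z_t|^2\,\d\nu_t\le\frac1\lambda\big(4e^{2\kappa}tJ(t)+I(t)\big).
\]
\item[(iii)] If $t\le1$, $J(t)<\infty$ and $u\in(\Testb)^n$, then
\[
\sum_i\int\la Z_t,\nabla u_i\ra^2\,\d\nu_t\le\sqrt{P_t(|g_u|^2)(x)\,J(t)}+\sqrt{P_th_u(x)\,I(t)} .
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) For $k\ge1$ let $\rho_s:=P_s\min\{p_{t_1},k\}$, $\sigma_s:=\rho_s+1/k$ and $\varphi_s:=\log(k\sigma_s)$. For $s>0$ the functions $\rho_s$ and $\varphi_s$ are in $\Test$, and $|\nabla\rho_s|$ is bounded locally uniformly in $s$. The curve $\rho_s$ is continuous on $[0,\infty)$ and $C^1$ on $(0,\infty)$ with values in $W^{1,2}$. Hence $I_k(s):=\int|\nabla\rho_s|^2/\sigma_s\dm$ has the same regularity, and $I_k(0)\le I(t_1)$. From $\Delta\rho=\sigma(\Delta\varphi+|\nabla\varphi|^2)$ we get
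\[
\la\nabla\varphi,\nabla\Delta\rho\ra=|\nabla\varphi|^2\Delta\rho+\la\nabla\rho,\nabla|\nabla\varphi|^2\ra+\sigma\la\nabla\varphi,\nabla\Delta\varphi\ra,
\]
and the integrals of the first two terms on the right cancel. Therefore, by \eqref{bochner},
\begin{align*}
I_k'&=\int2\la\nabla\varphi,\nabla\Delta\rho\ra-|\nabla\varphi|^2\Delta\rho\dm
=\int2\sigma\la\nabla\varphi,\nabla\Delta\varphi\ra-|\nabla\varphi|^2\Delta\rho\dm\\
&=-2\int\rho\,\d{\bf\Gamma}_2(\varphi)-\frac2k\int(\Delta\varphi)^2\dm
\le-2\int\sigma|\H_\varphi|^2\dm+2\kappa I_k .
\end{align*}
Multiply by $e^{-2\kappa(t_1+s)}$ and integrate over $(0,t_2-t_1)$. For fixed $s>0$ we have $\rho_s\to p_{t_1+s}$ in $\D(\Delta)$ as $k\to\infty$. Thus $|\nabla\rho_s|^2/\sigma_s$ and $\sigma_s|\H_{\varphi_s}|^2$ converge locally in measure to $p|Z|^2$ and $p|T|^2$ at time $t_1+s$, and Fatou's lemma concludes.

(ii) We may assume $J(t)<\infty$, and we drop the index $t$. For $\delta,\Lambda>0$ put $a:=p/(p+\delta)$ and $w:=\min\{a|Z|,\Lambda\}$. We claim that $w\in W^{1,2}$ and
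\begin{equation}\label{kato}
|\nabla w|\le|T|+\Lambda(1-a)|Z| .
\end{equation}
Indeed, the non-negative test functions $\rho_k:=P_{t/2}\min\{p_{t/2},k\}$ converge to $p$ in $\D(\Delta)$. Along a subsequence, $\rho_k$, $\nabla\rho_k$ and $\H_{\rho_k}$ converge a.e. and are dominated in $L^2$. Let $\varphi_k:=\log(1+\rho_k/\delta)$ and $w_k:=\min\{|\nabla\varphi_k|,\Lambda\}$. Then $w_k\to w$ in $L^2$ and
\[
|\nabla w_k|\le\chi_{\{|\nabla\varphi_k|\le\Lambda\}}|\H_{\varphi_k}|\le\delta^{-1}\big(|\H_{\rho_k}|+\Lambda|\nabla\rho_k|\big).
\]
By lower semicontinuity of weak gradients, $w\in W^{1,2}$ and
\[
|\nabla w|\le\limsup_k|\nabla w_k|\le\chi_{\{a|Z|\le\Lambda\}}\,\big|aT+a(1-a)Z\otimes Z\big|,
\]
which gives \eqref{kato}.

Since $\log\int e^{\lambda\chi_B}\d\nu\le\log2\le1$, the variational inequality for the entropy, Lemma \ref{lsi} and \eqref{kato} yield
\[
\lambda\int_Bw^2\,\d\nu\le4e^{2\kappa}t\int\big(|T|+\Lambda(1-a)|Z|\big)^2\d\nu+\int w^2\,\d\nu .
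\]
Let first $\delta\to0$, so that $a\uparrow1$, and then $\Lambda\to\infty$.

(iii) For $\rho\in\Test$, integrating $\la\nabla\rho,\nabla u_i\ra\Delta u_i$ by parts and using \eqref{leib} gives
\[
\int\sum_i\H_\rho(\nabla u_i,\nabla u_i)+\la\nabla\rho,Y_u\ra\dm=0 .
\]
By density this holds for $\rho=p_t$, in which case it reads
\[
\sum_i\int\la Z_t,\nabla u_i\ra^2\,\d\nu_t=-\int\sum_iT_t(\nabla u_i,\nabla u_i)\,\d\nu_t-\int\la Z_t,Y_u\ra\,\d\nu_t .
\]
Now use the Cauchy-Schwarz inequality and $|\sum_i\nabla u_i\otimes\nabla u_i|=|g_u|$.
\end{proof}

The next definition is a heat kernel version of the almost splitting maps of Cheeger-Colding \cite{CC} (see also \cite{BPS}). The case $n=0$, in which $u$ is the empty tuple, is allowed.

\begin{definition}[Regular point]
Let $0\le n<\infty$, $u\in(\Testb)^n$ and $0<\tau\le\eps<1$. A point $x$ is \emph{$(\eps,\tau)$-regular for $u$} if $\tau\|\Delta u\|_\infty^2\le\eps$ and
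\[
\sup_{0<t\le\tau}P_t\chi_{X\setminus E_n}(x)\le\eps,\qquad
\sup_{0<t\le\tau}P_t(|g_u-\Id|^2)(x)\le\eps,\qquad
\int_0^\tau P_th_u(x)\,\d t\le\eps .
\]
\end{definition}

By Fubini's theorem $\int_0^1P_th_u\,\d t$ is finite a.e. So Proposition \ref{heat}(d) and \eqref{cover} show that, for each $\eps$, almost every point of $E_n$ is $(\eps,\tau)$-regular for some $\tau$ and some $u\in\mathcal A^n$.

From now on $\omega$ denotes a non-negative quantity which depends only on $\eps,n,\kappa$ and tends to $0$ as $\eps\to0$. It may change at each occurrence. Statements involving $\omega$ are made for $\eps$ below a threshold depending only on $n$ and $\kappa$.

\begin{theorem}\label{th-fisher}
Let $x$ be $(\eps,\tau)$-regular for some $u\in(\Testb)^n$. Then, for $0<t\le\tau$,
\begin{equation}\label{fisher}
I_x(t)\le\frac{n+\omega}{2t},
\end{equation}
and consequently
\begin{equation}\label{moment}
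\int\d^2(x,\cdot)\,\d\nu_{x,t}\le(2n+\omega)t,\qquad
\Ent(\nu_{x,t})\le\Ent(\nu_{x,\tau})+\frac{n+\omega}2\log\frac\tau t .
\end{equation}
\end{theorem}
\begin{proof}
Let $B$ be the complement of $E_n\cap\{|g_u-\Id|\le\eps^{1/4}\}$. For $t\le\tau$ we have $\nu_t(B)\le\eps+\sqrt\eps$ and $P_t(|g_u|^2)(x)\le(\sqrt n+\sqrt\eps)^2$. Outside $B$ the fields $\nabla u_i$ form a basis, so $|Z_t|^2\le(1+\omega)\sum_i\la Z_t,\nabla u_i\ra^2$ there. Using Lemma \ref{three}(iii) outside $B$ and Lemma \ref{three}(ii) on $B$, we find for a.e. $t\le\tau$
\[
I\le(1+\omega)\Big((\sqrt n+\sqrt\eps)\sqrt J+\sqrt\eps\,I+\frac{P_th_u(x)}{\sqrt\eps}\Big)+\omega(tJ+I).
\]
Since $I$ is finite, we can absorb its multiples on the left and obtain
\[
I\le(\sqrt n+\omega)\sqrt J+\omega tJ+b(t),\qquad\text{where }b\ge0,\quad\int_0^\tau b\,\d t\le\omega .
\]
Let $\gamma\in\{2,4\}$, $\bar I:=e^{-2\kappa t}I$ and $\bar J:=e^{-2\kappa t}J$. Young's inequality gives
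\[
\bar I\le\frac{\gamma(n+\omega)}{8t}+\frac2\gamma\,t\bar J+b .
\]
By Lemma \ref{three}(i), $\bar I$ is non-increasing and $\bar I'\le-2\bar J$ as distributions. Hence, on $(0,\tau)$,
\[
(t^\gamma\bar I)'\le\gamma t^{\gamma-1}\Big(\bar I-\frac2\gamma\,t\bar J\Big)\le\frac{\gamma^2(n+\omega)}8\,t^{\gamma-2}+\gamma t^{\gamma-1}b .
\]
If we know that $t^\gamma\bar I(t)\to0$ as $t\to0$, we can integrate from $0$ and get
\begin{equation}\label{boot}
t\bar I(t)\le\frac{\gamma^2}{8(\gamma-1)}\,n+\omega\qquad\text{for all }t\le\tau .
\end{equation}
For $\gamma=4$ this hypothesis holds by Proposition \ref{heat}(a). So $t\bar I$ is bounded, and the hypothesis holds for $\gamma=2$ as well. Since $\tau\le\eps$, inequality \eqref{boot} with $\gamma=2$ gives \eqref{fisher}.

Finally, \eqref{moment} follows from Proposition \ref{heat}(a), because the second moment equals $W_2^2(\delta_x,\nu_t)\le(\int_0^t\sqrt I\,\d s)^2$.
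\end{proof}

\section{Constancy of the dimension}\label{sec-const}

We start with two lemmas. The first is Malliavin's criterion for absolute continuity \cite{Mal}.

\begin{lemma}\label{malliavin}
Let $k\ge1$, $v\in\Test^k$, and let $\eta\in W^{1,2}\cap L^\infty$ have bounded support. Put $W_i:=\eta\sum_j({\rm adj}\,g_v)_{ij}\nabla v_j$, where ${\rm adj}$ denotes the adjugate matrix. Then $v_\#(\eta\det g_v\,\mm)=\rho\Le^k$ for some $\rho\in BV(\R^k)$, and
\begin{equation}\label{mall}
\partial_i\rho=v_\#(\dv W_i\,\mm)\quad\text{as distributions.}
\end{equation}
In particular $v_\#(\mm|_{\{\det g_v>0\}})\ll\Le^k$, and $\mm\ll\Ha^k$ on $\{\dloc\ge k\}$.
\end{lemma}
\begin{proof}
The coefficients of $W_i$ are bounded Sobolev functions with bounded support. So $\dv W_i\in L^1\cap L^2$, and its integral is zero. As $\la W_i,\nabla v_j\ra=\delta_{ij}\,\eta\det g_v$, every $\psi\in C_c^\infty(\R^k)$ satisfies
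\[
\int(\partial_i\psi)\circ v\ \eta\det g_v\dm=\int\la\nabla(\psi\circ v),W_i\ra\dm=-\int\psi\circ v\,\dv W_i\dm .
\]
A finite measure on $\R^k$ whose partial derivatives are finite measures has a $BV$ density, and this proves the first part. Letting $\eta$ range over Lipschitz cut-off functions gives the absolute continuity of the image measure. The last assertion follows from \eqref{cover}, since $v$ maps $\Ha^k$-negligible sets to $\Le^k$-negligible sets.
\end{proof}

The second lemma is a quadratic version of the commutator estimate \cite[Lemma 5.8]{AT}, proved by the same interpolation. For complex $\varphi\in L^2$ put
\[
Q_\tau(\varphi):=\|P_{\tau/2}\varphi\|_2^2=\iint\varphi(x)\overline{\varphi(y)}\,p_\tau(x,y)\dm(y)\dm(x).
\]

\begin{lemma}\label{commutator}
Let $f$ and $F_t$ be as in Proposition \ref{flow}, let $\varphi_0\in L^1\cap L^\infty$, and define $\varphi_t$ by $\varphi_t\mm=(F_t)_\#(\varphi_0\mm)$. There is $C=C(f,\kappa)$ such that
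\[
|Q_\tau(\varphi_t)-Q_\tau(\varphi_0)|\le Ct\big(\|\varphi_0\|_4^2+\|\varphi_0\|_2^2\big)\qquad\text{for all }t,\tau\in(0,1].
\]
\end{lemma}
\begin{proof}
We may assume that $\varphi_0$ is real. By duality, $\|\varphi_t\|_q\le e^{Lt}\|\varphi_0\|_q$ for all $q\in[1,\infty]$. Apply \eqref{ode} to the functions $P_{\tau/2}\psi$, $\psi\in L^2$, and integrate against $\varphi_0$. This shows that $t\mapsto P_{\tau/2}\varphi_t$ is Lipschitz from $[0,1]$ to $L^2$, and that
\[
\frac{\d}{\d t}Q_\tau(\varphi_t)=2\int\varphi_t\la\nabla f,\nabla P_\tau\varphi_t\ra\dm\qquad\text{for a.e. }t.
\]
Fix $t$, write $\varphi=\varphi_t$, and for $s\in[0,\tau/2]$ put $\alpha:=P_s\varphi$, $\beta:=P_{\tau-s}\varphi$ and $G(s):=\int\alpha\la\nabla f,\nabla\beta\ra\dm$. It suffices to prove $|G(0)|\le C(\|\varphi\|_4^2+\|\varphi\|_2^2)$.

At $s=\tau/2$ we have $\alpha=\beta$, so $|G(\tau/2)|=\frac12|\int\alpha^2\Delta f\dm|\le L\|\varphi\|_2^2$. For $0<s<\tau/2$ both $\alpha$ and $\beta$ are test functions. Integrating by parts and using \eqref{leib},
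\begin{align*}
G'(s)&=\int\Delta\alpha\la\nabla f,\nabla\beta\ra+\Delta\beta\la\nabla f,\nabla\alpha\ra+\alpha\,\Delta\beta\,\Delta f\dm\\
&=\int-2\H_f(\nabla\alpha,\nabla\beta)+\Delta f\big(\la\nabla\alpha,\nabla\beta\ra+\alpha\Delta\beta\big)\dm .
\end{align*}
Proposition \ref{heat}(b) gives $\|\nabla P_s\varphi\|_q\le Cs^{-1/2}\|\varphi\|_q$ for $q=2,4$, and the spectral theorem gives $\|\Delta\beta\|_2\le2\|\varphi\|_2/\tau$. Since $|\H_f|\in L^2$, we obtain $|G'(s)|\le C(s\tau)^{-1/2}(\|\varphi\|_4^2+\|\varphi\|_2^2)$. The integral of $(s\tau)^{-1/2}$ over $(0,\tau/2)$ is $\sqrt2$, and the lemma follows.
\end{proof}

\begin{theorem}\label{th-const}
There is $n\in\{1,2,\dots,\infty\}$ such that $\dloc=n$ a.e. on $X$.
\end{theorem}
\begin{proof}
Suppose that $\dloc$ is not a.e. infinite. Let $n\ge0$ be the least integer with $\mm(E_n)>0$, and write $E=E_n$. Thus $\dloc\ge n+1$ a.e. outside $E$.

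\emph{Step 1: the size of the heat kernel on $E$.} For $x\in X$ put
\[
\pi_\tau(x):=\nu_{x,\tau}\big(\{y:\ p_\tau(x,y)>\tau^{-(2n+1)/4}\}\big).
\]
We claim that
\begin{equation}\label{tail}
\limsup_{\tau\to0}\pi_\tau(x)\le\frac{2n}{2n+1}\qquad\text{for a.e. }x\in E.
\end{equation}
Applying \eqref{moment} along a sequence $\eps\to0$ gives $\Ent(\nu_{x,\tau})\le(\frac n2+o(1))\log\frac1\tau$ for a.e. $x\in E$. For $p>0$ and $z\ge0$ one has $p(\log p)^-\le pz+e^{-z}$. Taking $z=c\,\d^2(x,\cdot)$ with $c$ large, we see that $\int(\log p_\tau(x,\cdot))^-\d\nu_{x,\tau}$ stays bounded as $\tau\to0$. Hence $\int(\log p_\tau(x,\cdot))^+\d\nu_{x,\tau}\le(\frac n2+o(1))\log\frac1\tau$, and \eqref{tail} is Markov's inequality.

\emph{Step 2: little mass enters $E$ in a short time.} Let $f\in\Testb$, let $F_t$ be its flow, and put $N_t:=F_t^{-1}(E)\setminus E$. We claim that there is $C=C(f,n,\kappa)$ with
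\begin{equation}\label{quadratic}
\mm(N_t)\le Ct^2\qquad\text{for all small }t>0.
\end{equation}
Consider disjoint Borel sets $S_1,\dots,S_l\subset N_t$ of finite measure, together with maps $v^1,\dots,v^l\in\mathcal A^{n+1}$ such that each $v^j_\#(\mm|_{S_j})$ has bounded density with respect to $\Le^{n+1}$. By \eqref{cover} and Lemma \ref{malliavin}, $\mm(N_t)$ is the supremum of $\mm(S)$ over the unions $S=\bigcup_jS_j$ of such families. Fix one, and let $v:=v^j$ on $S_j$. Then $v_\#(\mm|_S)\le\Lambda\Le^{n+1}$ for some $\Lambda<\infty$.

Define $R=R(\tau)$ by $R^{n+1}=\tau^{-(4n+3)/8}$, so that $R^2\tau\to0$ as $\tau\to0$. Apply Lemma \ref{commutator} to $\varphi_0=\chi_Se^{i\xi\cdot v}$, and average over $\xi\in\R^{n+1}$ with respect to the centered Gaussian measure of covariance $R^2\Id$. With $k(x,y):=e^{-R^2|v(x)-v(y)|^2/2}$ and
\[
A_\tau:=\iint_{S\times S}k(x,y)\,p_\tau(x,y)\dm\dm,\qquad
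B_\tau:=\iint_{S\times S}k(x,y)\,p_\tau(F_tx,F_ty)\dm\dm,
\]
the result is
\begin{equation}\label{AB}
A_\tau-B_\tau\le Ct\big(\mm(S)^{1/2}+\mm(S)\big).
\end{equation}

To bound $A_\tau$ from below, keep only the sets $S_j\times S_j$. Use $e^{-z}\ge1-z$ and the inequality
\[
\iint|\psi(x)-\psi(y)|^2p_\tau(x,y)\dm\dm=2\int\psi(\psi-P_\tau\psi)\dm\le2\tau\int|\nabla\psi|^2\dm,
\]
valid for $\psi\in W^{1,2}$. This gives, as $\tau\to0$,
\[
A_\tau\ge\sum_j\Big(\int_{S_j}P_\tau\chi_{S_j}\dm-R^2\tau\sum_i\int|\nabla v^j_i|^2\dm\Big)\longrightarrow\mm(S).
\]

To bound $B_\tau$ from above, split the domain of integration. The pairs for which $p_\tau(F_tx,F_ty)\le\tau^{-(2n+1)/4}$ contribute at most
\[
\tau^{-(2n+1)/4}\,\mm(S)\,\Lambda\,(2\pi)^{(n+1)/2}R^{-(n+1)}=O(\tau^{1/8}).
\]
Since $k\le1$ and $r_t\le e^{Lt}$, the other pairs contribute at most $e^{Lt}\int_S\pi_\tau\circ F_t\dm$. Now $F_t(S)\subset E$ and $(F_t)_\#\mm\ll\mm$, so \eqref{tail} applies at $F_t(x)$ for a.e. $x\in S$. Letting $\tau\to0$ in \eqref{AB} and using Fatou's lemma, we get
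\[
\Big(1-\frac{2n}{2n+1}\,e^{Lt}\Big)\mm(S)\le Ct\big(\mm(S)^{1/2}+\mm(S)\big).
\]
The constants do not depend on $S$, $v$ or $\Lambda$, and \eqref{quadratic} follows.

\emph{Step 3: no mass enters $E$.} For $t>0$ and $l\ge1$, the semigroup law shows that almost all of $N_t$ lies in $\bigcup_{j=0}^{l-1}F_{jt/l}^{-1}(N_{t/l})$. Hence $\mm(N_t)\le l\,e^{Lt}C(t/l)^2$ for large $l$, and so $\mm(N_t)=0$. In other words $\chi_E\circ F_t\le\chi_E$ a.e. For every Lipschitz $\psi\ge0$ with bounded support it follows that
\begin{equation}\label{invariance}
\int_E\psi\,\frac{r_t-1}t\dm\le\int_E\frac{\psi\circ F_t-\psi}t\dm .
\end{equation}

We let $t\to0$. By \eqref{ode} and density, $\zeta\circ F_t\to\zeta$ in $L^1$ for every $\zeta\in L^1$. Using \eqref{ode} again, $(\psi\circ F_t-\psi)/t\to\la\nabla\psi,\nabla f\ra$ in $L^1$. Integrating over $X$, we see that the uniformly bounded functions $(r_t-1)/t$ converge to $-\Delta f$ weakly$^*$ in $L^\infty$. Thus \eqref{invariance} gives $-\int_E\psi\Delta f\dm\le\int_E\la\nabla\psi,\nabla f\ra\dm$. The same holds for $-f$, so this is an equality. By linearity and density it extends to $\psi\in W^{1,2}$ and $f\in\D(\Delta)$, and therefore
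\[
\int_E\psi\,\Delta f\dm=\int_Ef\,\Delta\psi\dm\qquad\text{for all }f,\psi\in\D(\Delta).
\]
Consequently $s\mapsto\int_EP_sf\,P_{t-s}\psi\dm$ is constant for all $f,\psi\in L^2$, which means that $P_t(\chi_Ef)=\chi_EP_tf$. Take $f=\chi_B$ with $B\subset E$ of finite positive measure. Then $P_t\chi_B$ vanishes a.e. outside $E$, while it is everywhere positive by \eqref{kernel}. Hence $\mm(X\setminus E)=0$.

It remains to exclude $n=0$. In that case all gradients would vanish and $P_t$ would be the identity, which contradicts \eqref{kernel} because $X$ is not a point.
\end{proof}

We call $n$ the \emph{dimension} of $M$.

\section{Rectifiability and the density}\label{sec-density}

In this section the dimension $n$ of $M$ is finite. The constant $2n$ in \eqref{moment} is the Euclidean one. We first show that this forces the distance from a regular point to agree with the Euclidean distance in the coordinates $u$, outside a set of small heat kernel measure.

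\begin{lemma}\label{onepoint}
Let $x$ be $(\eps,\tau)$-regular for $u\in(\Testb)^n$, and let $0<t\le\tau$.
\begin{itemize}
\item[(i)] If $\d(x,z)\le R\sqrt t$, then $|u(z)-u(x)|\le\d(x,z)+\omega_R\sqrt t$. Here $\omega_R$ depends also on $R$, and tends to $0$ with $\eps$ for fixed $R$.
\item[(ii)] The law of $(u-u(x))/\sqrt t$ under $\nu_{x,t}$ is at Prokhorov distance at most $\omega$ from the centered Gaussian measure on $\R^n$ of covariance $2\,\Id$.
\item[(iii)] The set $\{z:\ |\d(x,z)-|u(z)-u(x)||>\omega\sqrt t\}$ has $\nu_{x,t}$-measure at most $\omega$.
\end{itemize}
\end{lemma}
\begin{proof}
For $f\in\Testb$ the identity $P_tf-f=\int_0^tP_s\Delta f\,\d s$ holds at every point, both sides being continuous.

(i) Let $f=\xi\cdot u$ with $\xi\in\R^n$, $|\xi|=1$. Then $|P_tf-f|\le t\|\Delta u\|_\infty\le\sqrt{\eps t}$ and $|\nabla f|^2\le1+|g_u-\Id|$. By Proposition \ref{heat}(b) and (c), on the ball of radius $(R+1)\sqrt t$ around $x$ we have
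\[
(\lip P_tf)^2\le e^{2\kappa t}\big(1+P_t|g_u-\Id|\big)\le e^{2\kappa\eps}\big(1+e^{C(R+1)^2}\sqrt\eps\big).
\]
Integrate this along almost minimizing curves from $x$ to $z$, and optimize in $\xi$.

(ii) For $\xi\in\R^n$ let $F:=e^{i\xi\cdot(u-u(x))/\sqrt t}$ and $\phi(s):=P_sF(x)$. Up to additive constants, the real and imaginary parts of $F$ are in $\Testb$, and
\[
\Delta F=F\Big(\frac{i\,\xi\cdot\Delta u}{\sqrt t}-\frac{\xi\cdot g_u\xi}t\Big).
\]
So $|\phi'+|\xi|^2\phi/t|\le(|\xi|+|\xi|^2)\sqrt\eps/t$ on $(0,t)$. As $\phi(0)=1$, we get $|\phi(t)-e^{-|\xi|^2}|\le(|\xi|+|\xi|^2)\sqrt\eps$. The claim follows from L\'evy's continuity theorem.

(iii) Regard $a:=\d(x,\cdot)/\sqrt t$ and $b:=|u-u(x)|/\sqrt t$ as random variables under $\nu_{x,t}$. It suffices to show that $a_j-b_j\to0$ in probability along any sequence of data $(M_j,u_j,x_j,\tau_j,t_j)$ with $n,\kappa$ fixed and $\eps_j\to0$. By \eqref{moment} and (ii), the laws of $(a_j,b_j)$ on $\R^2$ are tight. Let $(a,b)$ be a subsequential limit in law. Then $\mathbb E\,a^2\le2n$ by \eqref{moment}, $\mathbb E\,b^2=2n$ by (ii), and $0\le b\le a$ almost surely by (i). Hence $a=b$ almost surely.
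\end{proof}

To compare two regular points we use their heat kernels at the time $\d^2(x,y)$, together with the Harnack inequality. This device is taken from Ambrosio-Bru\`e-Trevisan \cite{ABT}.

\begin{proposition}\label{bilip}
If $x$ and $y$ are $(\eps,\tau)$-regular for $u\in(\Testb)^n$ and $\d(x,y)\le\sqrt\tau$, then
\begin{equation}\label{eq-bilip}
(1-\omega)\,\d(x,y)\le|u(x)-u(y)|\le(1+\omega)\,\d(x,y).
\end{equation}
\end{proposition}
\begin{proof}
Let $r:=\d(x,y)>0$ and $t:=r^2$. The upper bound is Lemma \ref{onepoint}(i). Let $B_x$ and $B_y$ be the exceptional sets of Lemma \ref{onepoint}(iii) for $x$ and $y$. By Proposition \ref{heat}(c) we have $\nu_{x,t}(B_y)^2\le e^C\nu_{y,t}(B_y)$, so $\nu_{x,t}(B_x\cup B_y)\le\omega$.

Fix $\delta>0$. By Lemma \ref{onepoint}(ii), for small $\eps$ the set $\{|u-u(x)|<\delta r\}$ has $\nu_{x,t}$-measure at least some $c(n,\delta)>0$. Hence, if $\eps$ is small in terms of $\delta,n,\kappa$, this set contains a point $z\notin B_x\cup B_y$. Then
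\begin{align*}
r\le\d(x,z)+\d(y,z)&\le|u(z)-u(x)|+|u(z)-u(y)|+2\omega r\\
&\le|u(x)-u(y)|+2(\delta+\omega)r .
\end{align*}
Since $\delta$ is arbitrary, the lower bound follows.
\end{proof}

This already gives rectifiability. In order to differentiate the density we must integrate by parts inside a chart, so we need charts that carry Sobolev cut-off functions.

\begin{proposition}\label{charts}
Let $u\in(\Testb)^n$. Almost all of $\{|g_u-\Id|^2<\eps\}$ is covered by countably many sets $U=\{\eta>0\}$ with the following properties: $\eta\ge0$ is a bounded Borel function in $W^{1,2}$ with bounded support, $|g_u-\Id|^2\le\eps$ a.e. on $U$, and \eqref{eq-bilip} holds for all $x,y\in U$.
\end{proposition}
\begin{proof}
For rational $\tau\in(0,\eps]$ with $\tau\|\Delta u\|^2_\infty\le\eps$, define
\[
\Phi_\tau:=\sup_{0<t\le\tau}P_t(|g_u-\Id|^2),\qquad\Psi_\tau:=\int_0^\infty e^{-t/\tau}P_th_u\,\d t .
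\]
As $\tau\downarrow0$ we have $\Phi_\tau\downarrow|g_u-\Id|^2$ a.e. by Proposition \ref{heat}(d), and $\Psi_\tau\downarrow0$ a.e. because $\|\Psi_\tau\|_1=\tau\|h_u\|_1$.

The function $f:=|g_u-\Id|^2-n=|g_u|^2-2\tr g_u$ is in $W^{1,2}\cap L^\infty$, and $\Phi_\tau-n$ is the supremum of $P_tf$ over rational $t\le\tau$. A maximum of finitely many of these functions is bounded in absolute value by $\sup_{t\in\Q}P_t|f|$, and its gradient is bounded by $e^\kappa\sup_{t\in\Q}P_t|\nabla f|$. Both bounds are in $L^2$, so $\Phi_\tau-n\in W^{1,2}$.

Let $\Psi^k$ be defined like $\Psi_\tau$, with $\min\{h_u,k\}$ in place of $h_u$. Then $\Psi^k\uparrow\Psi_\tau$ and $\tau^{-1}\Psi^k-\Delta\Psi^k=\min\{h_u,k\}$. Testing this equation with $\min\{\Psi^k,1\}$ gives $\int|\nabla\min\{\Psi^k,1\}|^2\dm\le\|h_u\|_1$. So $\min\{\Psi_\tau,1\}\in W^{1,2}$.

For $x_0$ in a countable dense subset of $X$, put
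\[
\eta:=(\eps-\Phi_\tau)^+\,(\eps-3\Psi_\tau)^+\,\big(\tfrac12\sqrt\tau-\d(\cdot,x_0)\big)^+ .
\]
These are bounded Sobolev functions with bounded support, and the sets $\{\eta>0\}$ cover almost all of $\{|g_u-\Id|^2<\eps\}$. On $\{\eta>0\}$ we have $|g_u-\Id|^2\le\Phi_\tau<\eps$ a.e. Moreover $\int_0^\tau P_th_u\,\d t\le3\Psi_\tau$, and $\mm(X\setminus E_n)=0$ by Theorem \ref{th-const}. Hence every point of $\{\eta>0\}$ is $(\eps,\tau)$-regular for $u$, and Proposition \ref{bilip} applies.
\end{proof}

\begin{theorem}\label{th-density}
Let $M$ be an $\rcdp$ space of dimension $n<\infty$.
\begin{itemize}
\item[(i)] For every $\delta>0$, almost all of $X$ is covered by countably many Borel sets which are $(1+\delta)$-bi-Lipschitz to bounded subsets of $\R^n$.
\item[(ii)] There are a countably $n$-rectifiable Borel set $\mathcal R$ and a Borel function $\theta:\mathcal R\to(0,\infty)$ such that $\mm=\theta\,\Ha^n|_{\mathcal R}$.
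\item[(iii)] The function $\theta$ is differentiable a.e. For all $f\in\D(\Delta)$ and $V\in H^{1,2}_H(TM)$ we have, $\mm$-a.e.,
\begin{equation}\label{eq-drift}
\Delta f=\tr\H_f+\la\nabla\log\theta,\nabla f\ra,\qquad\dv V=\tr\nabla V+\la\nabla\log\theta,V\ra .
\end{equation}
\end{itemize}
\end{theorem}
\begin{proof}
Part (i) follows from \eqref{cover} and Proposition \ref{charts}.

Fix $\eps\le1/4$ so small that $\omega\le1/2$ in \eqref{eq-bilip}, and cover almost all of $X$ by countably many charts $(U,u,\eta)$ as in Proposition \ref{charts}. Each $U$ has finite $\Ha^n$-measure, and $\mm\ll\Ha^n$ by Lemma \ref{malliavin}. The Radon-Nikodym theorem on the union of the charts gives (ii), with $\mathcal R$ the set where the density is positive and finite. Changing each $\eta$ on an $\mm$-negligible set, we may assume $U\subset\mathcal R$. Then $\mm$ and $\Ha^n$ have the same negligible subsets of $U$, and these correspond under $u$ to the $\Le^n$-negligible subsets of $u(U)$.

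It suffices to prove (iii) on one chart. Write $g=g_u$ and $g^{-1}=(g^{ij})$.

\emph{Step 1: the area formula.} We claim that
\begin{equation}\label{area}
\Le^n(u(B))=\int_B\sqrt{\det g}\,\d\Ha^n\qquad\text{for every Borel set }B\subset U.
\end{equation}
Let $\eps'>0$ be small, and write $\omega'$ for quantities tending to $0$ with $\eps'$. For $A\in GL_n(\Q)$ we have $g_{Au}=AgA^{\mathsf T}$, so the sets $\{|g_{Au}-\Id|^2<\eps'\}$ cover almost all of $U$. Apply Proposition \ref{charts} to the maps $Au$. We obtain a countable Borel partition of almost all of $B$ such that on each piece $B'$, for a suitable $A$, the map $Au$ is $(1+\omega')$-bi-Lipschitz and $\big||\det A|\sqrt{\det g}-1\big|\le\omega'$ a.e. Then $|\det A|\,\Le^n(u(B'))$ and $|\det A|\int_{B'}\sqrt{\det g}\,\d\Ha^n$ both lie between $(1-\omega')\Ha^n(B')$ and $(1+\omega')\Ha^n(B')$. So \eqref{area} holds on $B'$ up to a factor $1\pm\omega'$. Since $u$ is injective on $U$, we can sum over the pieces, and \eqref{area} follows as $\eps'\to0$.

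Consequently, if $\zeta\in L^1(\mm)$ vanishes outside $U$, then $u_\#(\zeta\mm)$ has a density $\rho[\zeta]$ with respect to $\Le^n$, and
\begin{equation}\label{push}
\rho[\zeta]\circ u=\frac{\zeta\,\theta}{\sqrt{\det g}}\qquad\text{a.e. on }U.
\end{equation}

\emph{Step 2: differentiability of $\theta$.} Let $c:=\eta\det g$ and $\rho:=\rho[c]$, and let $W_i$ be the vector fields of Lemma \ref{malliavin} for $v=u$. On $U$ we have $W_i=c\sum_jg^{ij}\nabla u_j$. Outside $U$ both $\eta$ and $\nabla\eta$ vanish a.e., hence so does $\dv W_i$. Thus \eqref{mall} says that $\rho\in W^{1,1}(\R^n)$ and $\partial_i\rho=\rho[\dv W_i]$.

Almost all of $\R^n$ is covered by countably many Borel sets on which $\rho$ and its gradient agree with a $C^1_c$ function and its gradient (see \cite[Section 6.6]{EG}). So $\rho\circ u$ is differentiable a.e. on $U$, and
\begin{equation}\label{chain}
\nabla(\rho\circ u)=\sum_j(\partial_j\rho)\circ u\ \nabla u_j .
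\end{equation}
For $w\in W^{1,2}\cap L^\infty$, the same argument with $w\eta$ in place of $\eta$ shows that $\rho[wc]\circ u$ is differentiable a.e. on $U$. By \eqref{push} this function equals $w\,(\rho\circ u)$, and $\rho\circ u>0$ a.e. on $U$. Hence $w$ is differentiable a.e. on $U$. This applies to $c$ and to the entries of $g$, and therefore $\theta=(\rho\circ u)\sqrt{\det g}/c$ is differentiable a.e. on $U$.

\emph{Step 3: the formula.} All identities in this step hold a.e. on $U$. By \eqref{chain} and \eqref{push},
\[
\la W_i,\nabla(\rho\circ u)\ra=c\,(\partial_i\rho)\circ u=(\rho\circ u)\dv W_i ,
\]
that is,
\begin{equation}\label{divW}
\dv W_i=\Big\la W_i,\ \nabla\log\theta+\nabla\log c-\frac12\nabla\log\det g\Big\ra .
\end{equation}
Let $f\in\Test$. Since the $\nabla u_i$ form a basis on $U$, we have $c\nabla f=\sum_i\la\nabla f,\nabla u_i\ra W_i$. This identity holds on all of $X$, because both sides vanish outside $U$. Taking the divergence and using \eqref{divW} and \eqref{leib}, we get
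\begin{align*}
c\Delta f+\la\nabla c,\nabla f\ra={}&c\,\Big\la\nabla f,\ \nabla\log\theta+\nabla\log c-\frac12\nabla\log\det g\Big\ra\\
&+c\sum_{i,j}g^{ij}\H_f(\nabla u_i,\nabla u_j)+c\sum_{i,j}g^{ij}\H_{u_i}(\nabla f,\nabla u_j).
\end{align*}
The first sum is $\tr\H_f$. By \eqref{leib}, the second sum equals
\[
\frac12\sum_{i,j}g^{ij}\la\nabla f,\nabla g_{ij}\ra=\frac12\la\nabla f,\nabla\log\det g\ra .
\]
After cancellation and division by $c$ we are left with the first identity in \eqref{eq-drift}. By the Leibniz rule, the second one follows for $V=f'\nabla f$ with $f,f'\in\Test$. Both extend by linearity and density, since each term is continuous with respect to local convergence in measure.
\end{proof}

\section{$N$-Ricci tensor}

We can now restate the criterion of Proposition \ref{han} in terms of the Hausdorff dimension and the density. We write $\bRic\ge K$ to mean $\bRic(V,V)\ge K|V|^2\mm$ for all $V\in H^{1,2}_H(TM)$.

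\begin{theorem}\label{th-main}
Let $M=(X,\d,\mm)$ be an $\rcdp$ space which is not a point, and let $K\in\R$, $N\in[1,\infty)$. The following are equivalent:
\begin{itemize}
\item[(a)] there is a Borel set $B$ with $\mm(B)>0$ and $\Ha^{\lfloor N\rfloor+1}(B)=0$;
\item[(b)] $\dloc\le N$ on a set of positive measure;
\item[(c)] $\dloc$ is a.e. equal to an integer $n\in[1,N]$.
\end{itemize}
If they hold, then $\mm=\theta\,\Ha^n|_{\mathcal R}$, where $\mathcal R$ is countably $n$-rectifiable and $\theta>0$ is differentiable a.e., and for $N>n$
\begin{equation}\label{ricn}
\bRic_N(V,V)=\bRic(V,V)-\frac{\la\nabla\log\theta,V\ra^2}{N-n}\,\mm\qquad\text{for all }V\in H^{1,2}_H(TM).
\end{equation}
Moreover, $M$ is $\rcdkn$ if and only if (a) holds together with one of the following:
\begin{itemize}
\item[(1)] $N>n$, and for all $V\in H^{1,2}_H(TM)$
\[
\bRic(V,V)\ge\Big(K|V|^2+\frac{\la\nabla\log\theta,V\ra^2}{N-n}\Big)\mm;
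\]
\item[(2)] $N=n$, $\theta$ is a.e. constant, and $\bRic\ge K$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $n\le\infty$ be the dimension of $M$. The equivalence of (b) and (c) is Theorem \ref{th-const}. If $n>N$, then $\mm\ll\Ha^{\lfloor N\rfloor+1}$ by Lemma \ref{malliavin}, so (a) fails. If $n\le N$, then any chart of positive measure in Theorem \ref{th-density}(i) satisfies (a). Thus (a) and (c) are equivalent.

The description of $\mm$ is contained in Theorem \ref{th-density}. Inserting \eqref{eq-drift} in the definition of $\bRic_N$ gives \eqref{ricn}.

Assume (a), and either (1) or (2). By \eqref{eq-drift} and \eqref{ricn} all the conditions of Proposition \ref{han} hold, so $M$ is $\rcdkn$.

Conversely, let $M$ be $\rcdkn$. Proposition \ref{han} gives (b), hence (a), and it gives $\bRic_N\ge K$. For $N>n$ this is (1). For $N=n$ it says $\bRic\ge K$, and it remains to see that $\theta$ is constant. The set of points where $\limsup_{r\to0}r^{-n}\mm(B_r(x))=\infty$ is $\Ha^n$-negligible by the usual covering argument, so it is $\mm$-negligible. By \cite[Theorem 1.3]{BGHZ}, an ${\rm RCD}^*(K,n)$ space in which this upper density is finite on a set of positive measure satisfies $\mm=c\Ha^n$ for a constant $c>0$.
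\end{proof}

The case $\vartheta\equiv1$ of the next result is \cite[Theorem 1.1]{BG} without the rectifiability assumption. It says that $(X,\d,\Ha^s)$ is non-collapsed in the sense of De Philippis-Gigli \cite{DG} as soon as it is $\rcd$.

\begin{corollary}\label{cor}
Let $(X,\d,\mm)$ be an $\rcd$ space which is not a point. Suppose that $\mm=\vartheta\,\Ha^s$ for some $s\in[0,\infty)$ and some Borel function $\vartheta:X\to[0,\infty)$ whose range is $\Le^1$-negligible. Then $s$ is a positive integer, the space is ${\rm RCD}^*(K,s)$, and $\mm=c\Ha^s$ for a constant $c>0$.
\end{corollary}
\begin{proof}
Let $n$ be the dimension. The set $\{\vartheta>0\}$ has full $\mm$-measure and is $\sigma$-finite for $\Ha^s$, so it is $\Ha^k$-negligible for every integer $k>s$. By Lemma \ref{malliavin} this forces $n\le s$. A chart of positive $\mm$-measure has positive $\Ha^s$-measure and finite $\Ha^n$-measure, so $s\le n$.

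Hence $s=n$ and $\theta=\vartheta$ $\mm$-a.e. Since $\theta$ is differentiable a.e. and takes its values in a negligible set, $\nabla\theta=0$. By \eqref{eq-drift} we have $\dv V=\tr\nabla V$ for all $V\in H^{1,2}_H(TM)$. Also $\bRic\ge K$, because the space is $\rcd$. Proposition \ref{han} now shows that it is ${\rm RCD}^*(K,n)$, and $\mm=c\Ha^n$ follows from \cite{BGHZ} as in the previous proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ABS} L. Ambrosio, E. Bru\`e and D. Semola, Rigidity of the 1-Bakry-\'Emery inequality and sets of finite perimeter in RCD spaces, \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{ABT} L. Ambrosio, E. Bru\`e and D. Trevisan, Lusin-type approximation of Sobolev by Lipschitz functions, in Gaussian and ${\rm RCD}(K,\infty)$ spaces, \emph{Adv. Math.} 339 (2018).

\bibitem{AGMR} L. Ambrosio, N. Gigli, A. Mondino and T. Rajala, Riemannian Ricci curvature lower bounds in metric measure spaces with $\sigma$-finite measure, \emph{Trans. Amer. Math. Soc.} 367 (2015).

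\bibitem{AGS-M} L. Ambrosio, N. Gigli and G. Savar\'e, Metric measure spaces with Riemannian Ricci curvature bounded from below, \emph{Duke Math. J.} 163 (2014).

\bibitem{AGS-B} L. Ambrosio, N. Gigli and G. Savar\'e, Bakry-\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds, \emph{Ann. Probab.} 43 (2015).

\bibitem{AT} L. Ambrosio and D. Trevisan, Well-posedness of Lagrangian flows and continuity equations in metric measure spaces, \emph{Anal. PDE} 7 (2014).

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{BG} C. Brena and L. Gennaioli, Improvement of the dimension bound for unweighted RCD spaces, arXiv:2608.30684 (2026).

\bibitem{BGHZ} C. Brena, N. Gigli, S. Honda and X. Zhu, Weakly non-collapsed RCD spaces are strongly non-collapsed, \emph{J. Reine Angew. Math.} 794 (2023).

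\bibitem{BPS} E. Bru\`e, E. Pasqualetto and D. Semola, Rectifiability of ${\rm RCD}(K,N)$ spaces via $\delta$-splitting maps, \emph{Ann. Fenn. Math.} 46 (2021).

\bibitem{BS} E. Bru\`e and D. Semola, Constancy of the dimension for ${\rm RCD}(K,N)$ spaces via regularity of Lagrangian flows, \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{CC} J. Cheeger and T. H. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, \emph{Ann. of Math.} 144 (1996).

\bibitem{CN} T. H. Colding and A. Naber, Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications, \emph{Ann. of Math.} 176 (2012).

\bibitem{DG} G. De Philippis and N. Gigli, Non-collapsed spaces with Ricci curvature bounded from below, \emph{J. \'Ec. polytech. Math.} 5 (2018).

\bibitem{DMR} G. De Philippis, A. Marchese and F. Rindler, On a conjecture of Cheeger, in \emph{Measure theory in non-smooth spaces}, De Gruyter, 2017.

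\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{G-N} N. Gigli, Nonsmooth differential geometry: an approach tailored for spaces with Ricci curvature bounded from below, \emph{Mem. Amer. Math. Soc.} 251 (2018).

\bibitem{GP} N. Gigli and E. Pasqualetto, Behaviour of the reference measure on RCD spaces under charts, arXiv:1607.05188.

\bibitem{Han} B.-X. Han, Ricci tensor on ${\rm RCD}^*(K,N)$ spaces, \emph{J. Geom. Anal.} 28 (2018); arXiv:1412.0441.

\bibitem{Ho1} S. Honda, New differential operator and noncollapsed RCD spaces, \emph{Geom. Topol.} 24 (2020).

\bibitem{Ho2} S. Honda, Collapsed Ricci limit spaces as non-collapsed RCD spaces, \emph{SIGMA} 16 (2020), 021.

\bibitem{KM} M. Kell and A. Mondino, On the volume measure of non-smooth spaces with Ricci curvature bounded below, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 18 (2018).

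\bibitem{Li} H. Li, Dimension-free Harnack inequalities on ${\rm RCD}(K,\infty)$ spaces, \emph{J. Theoret. Probab.} 29 (2016).

\bibitem{Mal} P. Malliavin, Stochastic calculus of variation and hypoelliptic operators, in \emph{Proceedings of the International Symposium on Stochastic Differential Equations (Kyoto, 1976)}, Wiley, 1978.

\bibitem{MN} A. Mondino and A. Naber, Structure theory of metric measure spaces with lower Ricci curvature bounds, \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem{Ni} L. Ni, The entropy formula for linear heat equation, \emph{J. Geom. Anal.} 14 (2004).

\bibitem{Ren} T. Ren, The regular set of Ricci limit spaces, arXiv:2610.41449 (2026).

\bibitem{Sav} G. Savar\'e, Self-improvement of the Bakry-\'Emery condition and Wasserstein contraction of the heat flow in ${\rm RCD}(K,\infty)$ metric measure spaces, \emph{Discrete Contin. Dyn. Syst.} 34 (2014).

\bibitem{Stein} E. M. Stein, \emph{Topics in harmonic analysis related to the Littlewood-Paley theory}, Princeton University Press, 1970.

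\bibitem{Tam} L. Tamanini, From Harnack inequality to heat kernel estimates on metric measure spaces and applications, arXiv:1907.07163.

\end{thebibliography}

\end{document}
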